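\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\unsat}{unsat}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{The Complexity of Approximating Tensor Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that estimating the rank of an $n\times n\times n$ tensor to within $\eps n^2$ is as hard, under randomized reductions, as deciding the existential theory of the underlying field. This holds for all finite fields and all fields of characteristic zero, and it is optimal up to the constant $\eps$. Over the rationals it follows that no algorithm achieves this error, regardless of running time. For a multiplicative error $1+\delta$ we give a single deterministic reduction that works over all fields at once. The main new tool is a dimension reduction theorem for tensor rank.
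\end{abstract}

\section{Introduction}

The \emph{rank} of a tensor $T\in\F^{n\times n\times n}$, written $\rk_\F(T)$, is the least number of terms $a\otimes b\otimes c$, with $a,b,c\in\F^n$, that add up to $T$. It lies between $0$ and $n^2$, and for a typical tensor it is of order $n^2$.

H{\aa}stad~\cite{H90} proved that computing the rank is $\NP$-hard. Schaefer and \v{S}tefankovi\v{c}~\cite{SS18} and Shitov~\cite{S16} then determined the complexity exactly: the problem is complete for $\exists\F$, the class of problems that reduce to the existential theory of $\F$. For finite fields this class is $\NP$. For $\F=\Q$ it contains undecidable problems, by the recent negative solution of Hilbert's tenth problem over $\Q$~\cite{O26,BB26}.

These results distinguish rank $r$ from rank $r+1$, so they leave open how well the rank can be estimated. It is known that some constant factor is hard to achieve~\cite{SWZ19,BIJL18,Sw18}; Swernofsky~\cite{Sw18} showed $\NP$-hardness for every factor below $1+1/1852$. This falls short in two respects. First, $\NP$-hardness does not see the field. It would be consistent with these results that the rank over $\Q$ can be computed to within one percent. Second, the hard instances have rank $O(n)$, because their rank is bounded from below by eliminating one slice at a time. So it would also be consistent that a polynomial-time algorithm finds the rank of every tensor up to an additive error $O(n)$, which is negligible for almost all tensors.

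Our main result is that even the coefficient of $n^2$ is as hard to find as the rank itself.

\begin{theorem}\label{thm:main}
There are constants $0<a<b$ with the following property. Let $\F$ be a finite field or a field of characteristic $0$. Given a system $S$ of polynomial equations with integer coefficients, one can construct in randomized polynomial time an $n\times n\times n$ tensor $T$ such that
\begin{itemize}
\item[$(i)$] if $S$ is solvable over $\F$, then $\rk_\F(T)\le an^2$;
\item[$(ii)$] if not, then $\rk_\F(T)\ge bn^2$ with probability at least $9/10$.
\end{itemize}
In characteristic $0$ the tensor has integer entries and does not depend on $\F$.
\end{theorem}

Since an error of $n^2$ is trivial to achieve, this determines the additive approximability of tensor rank up to a constant. Derandomizing our reduction would produce explicit tensors of quadratic rank, and no explicit tensors of superlinear rank are known. For a multiplicative gap we do not need randomness, and one tensor serves all fields.

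\begin{theorem}\label{thm:sparse}
There are constants $\delta>0$ and $\Delta$ with the following property. Given a system $S$ of polynomial equations with integer coefficients, one can construct in polynomial time a number $r$ and an integer $3r\times3r\times3r$ tensor $T$, with at most $\Delta$ nonzero entries in each slice, such that for every field $\F$,
\begin{itemize}
\item[$(i)$] if $S$ is solvable over $\F$, then $\rk_\F(T)=r$;
\item[$(ii)$] if not, then $\rk_\F(T)\ge(1+\delta)r$.
\end{itemize}
\end{theorem}

This statement is also optimal up to the constant, because the real rank of a tensor is at most three times its complex rank (Remark~\ref{rem:three}). We make no attempt to optimize $\delta$, and we do not improve the numerical factor in~\cite{Sw18}. Figure~\ref{fig:summary} lists the consequences for the usual fields.

\begin{figure}[htb]
\centering
\begin{tabular}{l|l|l}
$\F$ & factor $1+\delta$ & additive error $\eps n^2$\\ \hline
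finite & $\NP$-complete~\cite{BIJL18,Sw18} & $\NP$-complete\\
$\C$ & $\exists\C$-complete & $\exists\C$-complete\\
$\R$ & $\exists\R$-complete & $\exists\R$-complete\\
$\Q$ & undecidable & undecidable
\end{tabular}
\caption{Complexity of the gap versions of tensor rank. Completeness in the last column is under randomized reductions. The problems in the middle column were known to be $\NP$-hard.}\label{fig:summary}
\end{figure}

We get from Theorem~\ref{thm:sparse} to Theorem~\ref{thm:main} by shrinking the tensor while keeping its rank. If $T$ is an $n\times n\times n$ tensor and $Z_1,Z_2,Z_3$ are $n\times k$ matrices, the \emph{projection} of $T$ by $Z_1,Z_2,Z_3$ is the $k\times k\times k$ tensor $(Z_1^\tp\otimes Z_2^\tp\otimes Z_3^\tp)T$.

\begin{theorem}\label{thm:reduce}
Fix an integer $\Delta\ge1$ and $0<\eps\le1$, and put $C=2^{17}\Delta^{5/2}/\eps$. Let $n$ be sufficiently large, and let $k=\lceil C\sqrt n\,\rceil$. Let $T$ be an $n\times n\times n$ tensor all of whose slices have rank at most $\Delta$, and let $T'$ be its projection by $n\times k$ matrices with independent random entries. Then
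\[
\rk_\F(T)-\eps n\le\rk_\F(T')\le\rk_\F(T)
\]
holds with probability at least $9/10$, in each of the following senses:
\begin{itemize}
\item[$(i)$] for a finite field $\F$, if $T$ is a tensor over $\F$ and the entries of the matrices are uniform in $\F$;
\item[$(ii)$] for all fields $\F$ of characteristic $0$ simultaneously, if $T$ is rational and the entries of the matrices are uniform in $\{1,\dots,2^{n^3}\}$.
\end{itemize}
\end{theorem}

The dimension $O(\sqrt n)$ is best possible, since $T'$ has rank at most $k^2$. Random projections have been used to compute decompositions that are unique and remain so after projecting (see, e.g.,~\cite{STBV19}), and Bri\"et and Castro-Silva~\cite{BC22} studied random coordinate restrictions for other notions of rank. Theorem~\ref{thm:reduce} assumes nothing about the decompositions of $T$. It also applies to the rank over $\R$ and $\Q$, which is not determined by the geometry of secant varieties.

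\begin{remark}
The proof of Theorem~\ref{thm:sparse} follows the route from equations through a minimum rank problem to tensors that was taken in~\cite{SS18} and~\cite{BIJL18}. It starts from a PCP theorem that holds over all fields at once. Baartse and Meer~\cite{BM15} proved PCP theorems over $\R$ and $\C$ in the Blum--Shub--Smale model, and Stade~\cite{St26} proved one for $\exists\R$. We include a complete proof of the version we need, which adapts Dinur's gap amplification~\cite{D07}.
\end{remark}

\section{Definitions and Tools}

\subsection{Tensors}

We view a tensor as an element of $A\otimes B\otimes C$, for coordinate spaces $A$, $B$, $C$, and we identify $A\otimes B$ with a space of matrices. A \emph{slice} is the matrix obtained by fixing one of the three indices; it is \emph{frontal} if the third index is fixed. A tensor has rank at most $r$ if and only if its frontal slices lie in the span of $r$ matrices of rank at most $1$. Applying a linear map to one of the three factors does not increase the rank.

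The first lemma is the usual substitution method~\cite{H90,AFT11}.

\begin{lemma}\label{lem:subst}
Suppose that $s$ parallel slices of $T$ are linearly independent. Then one can add linear combinations of them to the remaining slices in that direction, and then delete them, so that the resulting tensor $T'$ satisfies $\rk(T)\ge\rk(T')+s$.
\end{lemma}
\begin{proof}
Say these are the first $s$ frontal slices, and let $T=\sum_i a_i\otimes b_i\otimes c_i$ be a shortest expansion. By independence, some $s$ of the $c_i$ restrict to a basis on the first $s$ coordinates. Project $C$ along their span onto the remaining coordinates.
\end{proof}

The next lemma goes back to Flanders~\cite{F62} for large fields. For small fields we use a halving argument, as Haramaty and Shpilka~\cite{HS10} do for quadratic forms.

\begin{lemma}\label{lem:flanders}
Over any field, let $Y\subseteq A\otimes B$ be a linear space of matrices of rank at most $\rho$. Then $Y\subseteq A_1\otimes B+A\otimes B_1$ for subspaces $A_1$, $B_1$ of dimension at most $2\rho$ each.
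\end{lemma}
\begin{proof}
We may assume that some $M_0\in Y$ has rank $\rho>0$, and choose bases in which $M_0=\left(\begin{smallmatrix}I_\rho&0\\0&0\end{smallmatrix}\right)$. Let $M\in Y$ have lower right block $D$. The matrix $\left(\begin{smallmatrix}M_0+M&0\\0&-M\end{smallmatrix}\right)$ has rank at most $2\rho$. It is equivalent to $\left(\begin{smallmatrix}M_0&-M\\-M&-M\end{smallmatrix}\right)$, which has the submatrix
\[
\begin{pmatrix}I_\rho&0&*\\0&0&-D\\ *&-D&*\end{pmatrix}
\]
of rank at least $\rho+2\rk(D)$. So $\rk(D)\le\rho/2$. Put the column space of $M_0$ into $A_1$ and its row space into $B_1$, and apply induction to the space of all blocks $D$.
\end{proof}

We need a version of rank that ignores a few directions in each factor. Let $\rk^{(\tau)}(T)$ be the least rank of the image of $T$ in $A/A_0\otimes B/B_0\otimes C/C_0$, over all subspaces with $\dim A_0+\dim B_0+\dim C_0\le\tau$.

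\begin{lemma}\label{lem:remove}
If all slices of $T$ have rank at most $\Delta$, then
\[\rk^{(\tau)}(T)\le\rk(T)\le\rk^{(\tau)}(T)+\Delta\tau.\]
\end{lemma}
\begin{proof}
The first inequality is clear. For the second, choose a set $I$ of coordinates onto which $A_0$ projects bijectively. Let $\pi$ be the projection of $A$ with kernel $A_0$ onto the vectors that vanish on $I$. The vector $a-\pi(a)$ depends only on the coordinates of $a$ in $I$. Hence applying $\pi$ changes $T$ by a sum of $|I|$ terms, each a vector times a slice of $T$, and this sum has rank at most $\Delta\dim A_0$. Slices in the other two directions still have rank at most $\Delta$, so we can repeat the step with $B_0$ and $C_0$. The result is isomorphic to the image of $T$ in the quotient.
\end{proof}

\subsection{Logic and Complexity}

A \emph{quadratic system} is a nonempty list of equations $\ell\cdot\ell'=\ell''$, repetitions allowed, where $\ell,\ell',\ell''$ are affine forms with integer coefficients. We require that in each equation the absolute values of all coefficients, including the constants, add up to at most $6$. By naming the intermediate results of a computation, any system of polynomial equations with integer coefficients can be turned, in polynomial time, into a quadratic system that is solvable over the same fields. Solvability over $\F$ is complete for $\exists\F$~\cite{BFS99,SS18}. In the other direction, $\rk_\F(T)\le r$ is itself a system of polynomial equations.

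We write $|S|$ for the number of equations of $S$, and $\unsat_\F(S)$ for the least fraction of them violated by an assignment with values in $\F$.

We use the standard fact that there are constants $d$ and $\lambda_0<1$, and for every $j$ a $d$-regular multigraph on $j$ vertices, constructible in time polynomial in $j$, whose random walk matrix has norm at most $\lambda_0$ on the vectors with sum zero (see~\cite{D07}). We call these graphs \emph{expanders}. In an expander, any set $X$ of at most half the vertices is left by at least $d(1-\lambda_0)|X|/2$ edges.

Call a quadratic system \emph{bounded} if each variable occurs in at most $d+1$ equations, and in at most one of the three forms of each equation.

\begin{lemma}\label{lem:bounded}
From a quadratic system $S$ one can compute in polynomial time a bounded system $S'$ with $|S|\le|S'|=O(|S|)$ such that, over every field, $S'$ is solvable if $S$ is, and $\unsat_\F(S')=\Omega(\unsat_\F(S))$. The implied constants are absolute.
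\end{lemma}
\begin{proof}
Replace each occurrence of a variable in a form by a new copy. Place an expander on the copies of each variable, and add the equation $0\cdot0=x-x'$ for each edge $xx'$ that is not a loop. Solutions of $S$ extend to $S'$.

Given an assignment for $S'$, give each old variable the most frequent value among its copies, and call the copies with other values deviant. Each other value is taken by at most half of the copies. By expansion, the number of deviant copies is at most a constant times the number of violated edge equations. An equation of $S$ can fail only if its counterpart in $S'$ fails or contains a deviant copy.
\end{proof}

\subsection{Counting Parameters}\label{sec:count}

Let $\K$ be a finite field or $\C$; we treat the two cases together. A set $X\subseteq\K^N$ has \emph{codimension at least $c$} if $|X|\le|\K|^{N-c}$ in the finite case, and if $X$ is constructible of dimension at most $N-c$ in the complex case. Bounds on codimension are preserved under taking preimages by surjective linear maps. Moreover, the union of a family of sets of codimension at least $c$, indexed by $p$ parameters from $\K$, has codimension at least $c-p$. (Over $\C$ the family has to be constructible, as all of ours are.) For example, the $h\times p$ matrices of rank at most $j$ have codimension at least $hp-j(h+p)$.

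Over $\C$ we also use the following consequence of B\'ezout's inequality~\cite{H83}. If $X$ is a coordinate projection of the zero set in $\C^N$ of polynomials of degree at most $4$, and $X$ is not Zariski dense, then a nonzero polynomial of degree at most $4^N$ vanishes on $X$.

Let $Y$ be a linear space of $n_1\times n_2$ matrices. Call a pair of matrices $\alpha\in\K^{h\times n_1}$, $\beta\in\K^{h\times n_2}$ \emph{$\tau$-faithful} for $Y$ if every $y\in Y$ of rank at least $4\tau$ satisfies $\rk(\alpha y\beta^\tp)>\tau$. This is a form of rank condenser; compare~\cite{FG15}.

\begin{lemma}\label{lem:faithful}
Let $\tau\ge2$, $h\ge8\tau$, and $\dim Y\le\tau h/2$. If $\K$ is finite, at least $7/8$ of all pairs are $\tau$-faithful for $Y$. If $\K=\C$, all pairs outside a proper subvariety are.
\end{lemma}
\begin{proof}
Fix $y$ of rank at least $4\tau$. Looking at $4\tau$ independent columns of $y$, we see that the pairs with $\rk(\alpha y)\le2\tau$ have codimension at least $2\tau h-8\tau^2\ge\tau h$. If $\rk(\alpha y)>2\tau$, then looking at $2\tau$ independent rows of $\alpha y$, we see that the $\beta$ with $\rk(\alpha y\beta^\tp)\le\tau$ have codimension at least $\tau h-2\tau^2\ge3\tau h/4$. Taking the union over $y\in Y$, the unfaithful pairs are covered by two sets of codimension at least $\tau h/4\ge4$.
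\end{proof}

\section{Hardness of Approximating Tensor Rank}

In this section we first create a gap in a system of equations, then carry it to a matrix and to a sparse tensor, and finally shrink that tensor.

\subsection{A Gap Problem}

\begin{lemma}\label{lem:gap}
There is a constant $\gamma>0$ and a polynomial-time map from quadratic systems $S$ to bounded systems $S^*$, with $|S^*|\ge|S|$, such that for every field $\F$ the following holds. If $S$ is solvable over $\F$, then so is $S^*$. If not, then $\unsat_\F(S^*)\ge\gamma$.
\end{lemma}

The proof uses Dinur's amplification by random walks~\cite{D07}, with walks of random length as in~\cite{RS07}. It also uses the linearity test of~\cite{BLR93} and the quadratic test of~\cite{ALMSS98}. We run these tests on a box of integer points, which makes them independent of the field.

\begin{proof}
We construct a map $S\mapsto S''$ that preserves solvability and satisfies
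\begin{equation}\label{eq:double}
|S|\le|S''|=O(|S|),\qquad \unsat_\F(S'')\ge\min\{2\unsat_\F(S),\gamma_0\}
\end{equation}
for an absolute constant $\gamma_0>0$. An unsolvable system has $\unsat_\F(S)\ge1/|S|$. So $\lceil\log_2|S|\rceil$ applications of this map, followed by Lemma~\ref{lem:bounded}, prove the lemma. The map depends on an integer $t$, which we fix at the end. Constants in $\Omega(\cdot)$ do not depend on $t$ or $\F$.

\medskip\noindent\emph{Walks.}
Let $S'$ be given by Lemma~\ref{lem:bounded}. Form a graph whose vertices are the equations of $S'$, joining two of them if they share a variable. Add loops to make it $6d$-regular, and superimpose an expander. The random walk matrix of the resulting $7d$-regular graph has norm at most $\lambda=(6+\lambda_0)/7$ on the vectors with sum zero.

For a vertex $u$, let $E_u$ be the set of equations within distance $t$ of $u$, and let $X_u$ be the set of their variables. A \emph{view} at $u$ is either a solution $\sigma_u\in\F^{X_u}$ of $E_u$ or the symbol $\bot$. Two views are \emph{compatible} if neither is $\bot$ and they agree on their common variables. A \emph{test} consists of a walk $v_0,\dots,v_{2t}$ and an index $j\in\{1,\dots,2t\}$. Its \emph{ends} are $v_0$ and $v_j$, and it \emph{fails} if the views at its ends are incompatible. We claim that for any choice of views, a uniformly random test fails with probability
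\begin{equation}\label{eq:fail}
\Omega(\min\{t\unsat_\F(S'),1\}).
\end{equation}

For $v\in E_u$, let $\sigma_u(v)$ be the restriction of $\sigma_u$ to the variables of $v$, or $\bot$ if $\sigma_u=\bot$. Write $u\leftarrow v$ if $u$ is the end of a random walk from $v$ whose length is uniform in $\{0,\dots,t-1\}$. Let $\sigma^*(v)$ be a most likely value of $\sigma_u(v)$ for $u\leftarrow v$. Call an edge $vv'$ \emph{bad} if $\sigma^*(v)$ or $\sigma^*(v')$ is $\bot$, or if the two disagree on a variable. The values $\sigma^*(v)$ at the vertices without bad edges fit together to an assignment that satisfies all these equations. Hence the fraction $\varphi$ of directed edges that are bad is at least $\unsat_\F(S')/(7d)$.

Let $vv'$ be bad, and choose $u\leftarrow v$ and $u'\leftarrow v'$ independently. Then $\sigma_u$ and $\sigma_{u'}$ are incompatible with probability at least $1/4$. This is clear if both $\sigma^*(v)$ and $\sigma^*(v')$ have probability at least $1/2$. Suppose instead that, say, $\sigma^*(v)$ has probability less than $1/2$. Since $v\in E_{u'}$, compatibility requires $\sigma_u(v)=\sigma_{u'}(v)$, and for each fixed $u'$ this has probability less than $1/2$.

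For a failing test let $N$ be the number of $i\in\{1,\dots,t\}$ such that the $i$-th step of the walk is bad and $0\le j-i\le t-1$. For other tests let $N=0$. Given the $i$-th step, the parts of the walk before and after it are independent random walks. Summing over the $t^2$ values of $(i-1,j-i)$ gives
\[
\mathbb E N\ge\frac{t^2}{2t}\cdot\frac{\varphi}{4}=\frac{t\varphi}{8}.
\]
By the bound on the walk matrix, steps $i<i'$ are both bad with probability at most $\varphi^2+\lambda^{i'-i-1}\varphi$. Since $N$ is at most the number of bad steps among the first $t$,
\[
\mathbb E N^2\le t\varphi\Bigl(1+t\varphi+\frac{2}{1-\lambda}\Bigr).
\]
If $\varphi>0$, the inequality $\Pr[N>0]\ge(\mathbb EN)^2/\mathbb EN^2$ proves~\eqref{eq:fail}; otherwise there is nothing to prove.

\medskip\noindent\emph{Encoding.}
The system $S''$ has a variable $h_u(y)$ for each vertex $u$ and each $y\in\{0,1\}^{X_u}$. Its other variables, and all its equations, belong to individual tests.

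Consider a test with ends $u$ and $w$. Let $X$ consist of $X_u\cup X_w$ and one more variable $x_0$, which stands for the constant $1$; let $e_0$ be the corresponding unit vector. Each equation $e\in E_u\cup E_w$ reads $\langle Y_e,xx^\tp\rangle=0$ for an integer $X\times X$ matrix $Y_e$, where $\langle\cdot,\cdot\rangle$ is the entrywise inner product. Let $q\ge1$ bound the absolute values of the entries of all subset sums of the $Y_e$, and call an integer matrix \emph{small} if its entries obey this bound.

Put $\eta=1/100$ and $L=100q|X|^2$. Let $R$ and $R'$ be independent and uniform in $\{1,\dots,L\}^{X\times X}$. Adding a small matrix to $R$ changes its distribution by at most $\eta$ in total variation. Introduce a variable $f(Y)$ for each $Y\in\{-q,\dots,2L+q\}^{X\times X}$, and write $\partial f(Y)$ for $f(R+Y)-f(R)$. The test contributes six families of equations, with one equation for each outcome of the random choices:
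\begin{enumerate}
\item $f(R)+f(R')=f(R+R')$;
\item $\partial f(e_0e_0^\tp)=1$;
\item $\partial f(ye_0^\tp)\cdot\partial f(y'e_0^\tp)=\partial f(yy'^\tp)$, for random $y,y'\in\{0,1\}^X$;
\item $\partial f(\sum_{e\in I}Y_e)=0$, for a random subset $I$ of $E_u\cup E_w$;
\item $\partial f(ye_0^\tp)=h_u(y)$, for random $y\in\{0,1\}^{X_u}$, extended by zeros;
\item the same as the fifth family, with $w$ in place of $u$.
\end{enumerate}
The size of each family is bounded in terms of $t$. We repeat the families so that all of them, for all tests, have the same size. Then $S''$ is a quadratic system with $O_t(|S|)$ equations. A solution $x$ of $S'$ gives the solution $h_u(y)=y^\tp x$, $f(Y)=\langle Y,xx^\tp\rangle$ of $S''$.

\medskip\noindent\emph{Decoding.}
Over any field, a nonzero linear form is nonzero on at least half of the $0/1$ vectors. Consequently, a nonzero bilinear form is nonzero on at least a quarter of the pairs of such vectors. Given an assignment for $S''$, let $\sigma_u$ be the solution of $E_u$ such that $h_u(y)=y^\tp\sigma_u$ for more than $3/4$ of all $y$. There is at most one; if there is none, let $\sigma_u=\bot$.

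Suppose that in some test at most an $\eta$ fraction of each family is violated. We show that this test does not fail. Let $Y$ be small. By the first family, with probability at least $1-4\eta$,
\[
f(R+Y)+f(R')=f(R+R'+Y)=f(R)+f(R'+Y).
\]
So two independent samples of $\partial f(Y)$ agree with this probability. Hence $\partial f(Y)$ takes a single value $g(Y)$ with probability at least $1-4\eta$. If $Y$, $Y'$ and $Y+Y'$ are small, then with probability at least $1-13\eta>0$ the three differences
\[
f(R+Y)-f(R),\qquad f(R+Y+Y')-f(R+Y),\qquad f(R+Y+Y')-f(R)
\]
equal $g(Y)$, $g(Y')$ and $g(Y+Y')$. Thus $g(Y+Y')=g(Y)+g(Y')$. Building up a small matrix one unit at a time, we get $g(Y)=\langle Y,M\rangle$ for a fixed $M\in\F^{X\times X}$ and all small $Y$.

Put $x=Me_0$. The second family gives $x_0=1$. The third gives $(y^\tp x)(y'^\tp x)=y^\tp My'$ with probability at least $1-13\eta>3/4$, so $M=xx^\tp$. By the fourth, a random subset sum of the values $\langle Y_e,xx^\tp\rangle$ vanishes with probability at least $1-5\eta>1/2$, so $x$ solves $E_u\cup E_w$. By the last two, $h_u(y)$ and $h_w(y)$ agree with $y^\tp x$ with probability at least $1-5\eta>3/4$. So $\sigma_u$ and $\sigma_w$ are restrictions of $x$, and they are compatible.

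In every failing test, therefore, at least an $\eta/6$ fraction of the equations is violated. By~\eqref{eq:fail} and Lemma~\ref{lem:bounded}, $\unsat_\F(S'')=\Omega(\min\{t\unsat_\F(S),1\})$. A sufficiently large constant $t$ gives~\eqref{eq:double}.
\end{proof}

\subsection{A Minimum Rank Problem}

Take the system $S^*$ from Lemma~\ref{lem:gap}, and add the equation $x\cdot0=0$ for each of its variables $x$. Let $m$ be the resulting number of equations. Call two distinct equations \emph{neighbors} if they share a variable. Each equation has $O(1)$ neighbors. If $S$ is unsolvable over $\F$, then every assignment violates $\Omega(m)$ equations.

We build a $3m\times3m$ matrix by a variant of the construction in~\cite{SS18}. For each equation $e$, say $\ell\cdot\ell'=\ell''$, take new variables $y_e$, $y'_e$, and place the block
\[
M_e=\begin{pmatrix}1&y'_e&0\\ y_e&\ell''&y_e-\ell\\ 0&y'_e-\ell'&0\end{pmatrix}
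\]
on the diagonal. The coefficient matrices of $y_e$ and $y'_e$ have rank $1$.

A variable $x$ of $S^*$ now occurs at positions $(i_1,j_1),\dots,(i_q,j_q)$ in distinct blocks, with coefficients $\kappa_1,\dots,\kappa_q$. Add $\kappa_\nu x$ at position $(i_\nu,j_{\nu'})$ for all $\nu\ne\nu'$, so that the coefficient matrix of $x$ has rank $1$ as well. Finally, for each position outside the diagonal blocks that has been used in this way, add one new variable at that position. Writing $z=(z_1,\dots,z_s)$ for the list of all variables, we obtain a matrix
\[
M(z)=M(0)+\sum_{p=1}^s z_p\,u_p\otimes v_p .
\]
Here $s=O(m)$, and $M(0)$ is block diagonal. The integer vectors $u_p$ and $v_p$ have supports of size $O(1)$, and each index lies in $O(1)$ of these supports.

\begin{lemma}\label{lem:minrank}
Over every field $\F$ the following hold.
\begin{itemize}
\item[$(i)$] The matrices $u_p\otimes v_p$ are linearly independent.
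\item[$(ii)$] If $S$ is solvable, then for some $z$ the matrix $M(z)$ is block diagonal, with $m$ blocks of rank $1$.
\item[$(iii)$] For all $z$ we have $\rk M(z)\ge m$. If $S$ is unsolvable, then $\rk M(z)\ge m+\Omega(m)$.
\end{itemize}
\end{lemma}
\begin{proof}
For $(i)$, consider a vanishing linear combination. Positions $(2,1)$ and $(1,2)$ of block $e$ show that the coefficients of $y_e$ and $y'_e$ are zero. Position $(2,3)$ in the block of $x\cdot0=0$ then shows that the coefficient of $x$ is zero. The remaining matrices are distinct matrix units.

For $(ii)$, take a solution of $S^*$, put $y_e=\ell$ and $y'_e=\ell'$, and use the remaining variables to clear the entries outside the diagonal blocks. Then $M_e=(1,y_e,0)\otimes(1,y'_e,0)$.

For $(iii)$, note that the first row and the first column of each block have no nonzero entries outside that block. Pivoting on the $m$ upper left entries gives $\rk M(z)=m+\rk N$, where $N$ has the diagonal blocks
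\[
N_e=\begin{pmatrix}\ell''-y_ey'_e&y_e-\ell\\ y'_e-\ell'&0\end{pmatrix},
\]
and an off-diagonal block $(e,e')$ of $N$ is zero unless $e$ and $e'$ are neighbors. If $e$ is violated, then $N_e\ne0$. If $S$ is unsolvable, we can greedily choose $\Omega(m)$ violated equations no two of which are neighbors. They give a block diagonal submatrix of $N$ of rank $\Omega(m)$.
\end{proof}

\subsection{A Sparse Tensor Rank Problem}

In~\cite{SS18} the constant part $M(0)$ becomes a single slice of the tensor. That slice has rank at least $m$, so Theorem~\ref{thm:reduce} would not apply. We give each block its own slice instead, and we add slices that allow a row to be moved between neighboring blocks.

Let $e(i)$ be the block that contains row $i$. A \emph{move} is a pair $\mu=(i,e')$, where $e'$ is a neighbor of $e(i)$. There are $s'=O(m)$ moves. The space $A$ has a basis vector $a_i$ for each row of $M$. The space $B$ has a basis vector for each column of $M$, and a further basis vector $b_\mu$ for each move. The space $C$ has a basis vector $c_e$ for each block and a basis vector $c'_p$ for each variable. For $\mu=(i,e')$ put $a_\mu=a_i$ and $w_\mu=c_{e(i)}-c_{e'}$. Regarding each block as an element of $A\otimes B$, define
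\[
T=\sum_e M_e(0)\otimes c_e+\sum_p u_p\otimes v_p\otimes c'_p+\sum_\mu a_\mu\otimes b_\mu\otimes w_\mu .
\]

\begin{lemma}\label{lem:tensor}
Over every field, $\rk(T)\ge s+s'+\min_z\rk M(z)$. If $S$ is solvable, then $\rk(T)\le s+s'+m$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:minrank}$(i)$ we can apply Lemma~\ref{lem:subst} to the slices indexed by the $c'_p$. This does not change the slices $a_\mu\otimes w_\mu$ indexed by the $b_\mu$. These are linearly independent as well, so we can apply Lemma~\ref{lem:subst} again. We find that $\rk(T)-s-s'$ is at least the rank of a tensor
\[
\sum_e M_e(0)\otimes c_e+\sum_p u_p\otimes v_p\otimes \tilde c_p+\sum_\mu a_\mu\otimes \tilde b_\mu\otimes w_\mu ,
\]
for certain vectors $\tilde c_p$ and $\tilde b_\mu$. Add up all its frontal slices. The coordinates of each $w_\mu$ sum to zero, so the result is $M(z)$, where $z_p$ is the sum of the coordinates of $\tilde c_p$. This proves the lower bound.

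For the upper bound, take $z$ as in Lemma~\ref{lem:minrank}$(ii)$. For each $p$ choose a block $e_p$ that contains a row in the support of $u_p$. Every row in this support belongs to $e_p$ or to a neighbor of $e_p$. Consider
\[
D=\sum_e M_e(0)\otimes c_e+\sum_p z_p\,u_p\otimes v_p\otimes c_{e_p}-\sum_e M_e(z)\otimes c_e .
\]
The frontal slices of $D$ add up to zero, and row $i$ is nonzero only in the slices of $e(i)$ and its neighbors. Hence $D=\sum_\mu a_\mu\otimes g_\mu\otimes w_\mu$ for suitable $g_\mu\in B$. Therefore
\[
T=\sum_e M_e(z)\otimes c_e+\sum_p u_p\otimes v_p\otimes(c'_p-z_pc_{e_p})+\sum_\mu a_\mu\otimes(b_\mu+g_\mu)\otimes w_\mu ,
\]
which is a sum of $m+s+s'$ tensors of rank $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Convert $S$ to a quadratic system, construct $T$ as above, and put $r=m+s+s'=O(m)$. Each slice of $T$ has $O(1)$ nonzero entries. Each dimension is at most $3r$, and we pad with zeros. Lemmas~\ref{lem:minrank} and~\ref{lem:tensor} give $\rk_\F(T)=r$ if $S$ is solvable over $\F$, and $\rk_\F(T)\ge r+\Omega(m)$ otherwise.
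\end{proof}

\subsection{Dimension Reduction}

We prove Theorem~\ref{thm:reduce} one factor at a time. The idea is as follows. A short expansion of the projected tensor has too many parameters for a direct count. So we project its other two factors to a dimension $h$ that is much smaller than $k$. There the count works: if few matrices of rank $1$ span $k$ random combinations of the slices, then they span most of the space of slices. The auxiliary projection is chosen after the expansion. It therefore loses only matrices of low rank, and by Lemma~\ref{lem:flanders} these disappear when we ignore a few directions.

With $\Delta$, $\eps$, $n$ and $k$ as in Theorem~\ref{thm:reduce}, put
\[
r=\Delta n,\qquad \sigma=\lceil\sqrt r\,\rceil,\qquad h=2048\sigma,\qquad u=\lceil\eps n/(4\Delta)\rceil .
\]
Since $h\le4096\sqrt{\Delta n}$, the choice of $C$ gives $uk\ge8rh$ and $k\ge h$. For large $n$ we also have $k\le n$.

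Let $W$ be an $n_1\times n_2\times n$ tensor, where $n_1,n_2\le n$, whose frontal slices $W_1,\dots,W_n$ have rank at most $\Delta$. For a vector $\lambda$ write $W(\lambda)=\sum_j\lambda_jW_j$. For an $n\times k$ matrix $Z$, let $W_Z$ be the tensor whose frontal slices are the matrices $W(\lambda)$ for the columns $\lambda$ of $Z$.

\begin{lemma}\label{lem:onemode}
Let $n$ be sufficiently large, and let $\tau$ be an integer with $\sigma\le\tau\le256\sigma$. In each of the two settings of Theorem~\ref{thm:reduce}, a random $Z$ satisfies
\[
\rk^{(16\tau)}_\F(W)\le\rk^{(\tau)}_\F(W_Z)+\Delta u
\]
with probability at least $99/100$.
\end{lemma}

\begin{proof}
Let $\K=\F$ in the finite setting, and $\K=\C$ in characteristic $0$. We first describe a property of $Z$ that holds with high probability, and then show that it implies the inequality.

\medskip\noindent\emph{Typical matrices.}
A \emph{guess} consists of vectors $\bar a_i,\bar b_i\in\K^h$ for $i\le r$, vectors $\bar a'_j,\bar b'_j\in\K^h$ for $j\le\tau$, and a matrix $\Gamma\in\K^{k\times(k-\tau)}$ with independent columns. A guess and a pair $\alpha\in\K^{h\times n_1}$, $\beta\in\K^{h\times n_2}$ determine the linear spaces
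\begin{align*}
G&=\spn\{\bar a_i\otimes\bar b_i: i\le r\}+\sum_{j\le\tau}\bigl(\bar a'_j\otimes\K^h+\K^h\otimes\bar b'_j\bigr),\\
\Lambda&=\{\lambda\in\K^n:\alpha W(\lambda)\beta^\tp\in G\}.
\end{align*}
Call the triple $(Z,\alpha,\beta)$ \emph{exceptional} if there is a guess for which $\Lambda$ has codimension at least $u$ and contains all columns of $Z\Gamma$.

Fix $\alpha$, $\beta$, and a guess for which $\Lambda$ has codimension at least $u$. The map $Z\mapsto Z\Gamma$ is surjective. So the $Z$ for which $\Lambda$ contains the columns of $Z\Gamma$ have codimension at least $u(k-\tau)\ge uk/2\ge4rh$. A guess has at most $2rh+2\tau h+k^2$ parameters. Hence, for each pair $(\alpha,\beta)$, the $Z$ that complete it to an exceptional triple have codimension at least
\begin{equation}\label{eq:codim}
2rh-2\tau h-k^2\ge10 .
\end{equation}
The inequality holds for large $n$, because $rh$ is of order $n^{3/2}$, while $\tau h$ and $k^2$ are $O(n)$.

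For finite $\K$, call $Z$ \emph{typical} if $(Z,\alpha,\beta)$ is exceptional for at most half of all pairs $(\alpha,\beta)$. By~\eqref{eq:codim} and Markov's inequality, $Z$ is typical with probability at least $1-2^{-9}$.

For $\K=\C$, call $Z$ \emph{typical} if the pairs $(\alpha,\beta)$ for which $(Z,\alpha,\beta)$ is exceptional lie in a proper subvariety. By~\eqref{eq:codim} the exceptional triples are not Zariski dense. They are the projection of the solution set of a system of equations of degree at most $4$ in $N=O(n^2)$ unknowns. Besides $Z$, $\alpha$, $\beta$ and the guess, the unknowns are
\begin{itemize}
\item a left inverse of $\Gamma$;
\item for each column $\lambda$ of $Z\Gamma$, coefficients that express $\alpha W(\lambda)\beta^\tp$ as an element of $G$;
\item matrices $\xi_1,\dots,\xi_u$ orthogonal to $G$, and vectors $\lambda^{(1)},\dots,\lambda^{(u)}$, such that the values $\langle\xi_i,\alpha W(\lambda^{(j)})\beta^\tp\rangle$ form the identity matrix.
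\end{itemize}
As stated in Section~\ref{sec:count}, a nonzero polynomial $P(Z,\alpha,\beta)$ of degree at most $4^N$ then vanishes on all exceptional triples. By the Schwartz--Zippel lemma, $P(Z,\cdot,\cdot)$ is the zero polynomial with probability at most $4^N/2^{n^3}\le1/100$. If it is not the zero polynomial, then $Z$ is typical.

\medskip\noindent\emph{Lifting an expansion.}
Let $Z$ be typical, and put $r'=\rk^{(\tau)}_\F(W_Z)$. Then $r'\le\rk_\F(W)\le r$. There are subspaces $A_0$, $B_0$, $C_0$ of total dimension at most $\tau$, and vectors over $\F$, such that $W_Z$ and $\sum_{i\le r'}a_i\otimes b_i\otimes c_i$ have the same image in the quotient. In characteristic $0$ these data are defined over a finitely generated field, which embeds in $\C$. It is enough to prove the bound $r'+\Delta u$ over that field, so we may assume $\F\subseteq\K$ in both settings.

Put $V=\spn\{a_i\otimes b_i\}$, and let the columns of $\Gamma$ be $k-\tau$ independent vectors in $\F^k$ orthogonal to $C_0$. Contracting with these vectors shows that
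\begin{equation}\label{eq:contract}
W(\lambda)\in V+A_0\otimes B+A\otimes B_0\qquad\text{for every column $\lambda$ of $Z\Gamma$.}
\end{equation}
The space $Y=V+\spn\{W_1,\dots,W_n\}$ has dimension at most $2r\le\tau h/2$, and $h\ge8\tau$. By Lemma~\ref{lem:faithful} and the typicality of $Z$, there is a pair $(\alpha,\beta)$ over $\F$ that is $\tau$-faithful for $Y$ and for which $(Z,\alpha,\beta)$ is not exceptional. Indeed, in the finite setting we exclude at most $1/8+1/2$ of all pairs. In characteristic $0$ we exclude two proper subvarieties, and some rational point avoids both.

Consider the guess formed by the vectors $\alpha a_i$ and $\beta b_i$, by the images of bases of $A_0$ and $B_0$, all padded with zero vectors, and by $\Gamma$. By~\eqref{eq:contract}, its space $\Lambda$ contains the columns of $Z\Gamma$. The triple is not exceptional, so $\Lambda$ has codimension less than $u$. The spaces $G$ and $\Lambda$ are defined over $\F$, and from now on we work over $\F$.

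Let
\[
Y_0=\{y\in Y:\alpha y\beta^\tp\in(\alpha A_0)\otimes\F^h+\F^h\otimes(\beta B_0)\}.
\]
This is a linear space, and by the definition of $\Lambda$ we have $W(\Lambda)\subseteq V+Y_0$. For $y\in Y_0$ the matrix $\alpha y\beta^\tp$ has rank at most $\tau$. Since the pair is faithful, $y$ has rank less than $4\tau$. Lemma~\ref{lem:flanders} gives subspaces $A_1$, $B_1$ of total dimension at most $16\tau$ with $Y_0\subseteq A_1\otimes B+A\otimes B_1$.

Finally, choose a set $J$ of fewer than $u$ indices whose unit vectors, together with $\Lambda$, span $\F^n$. Every frontal slice of $W$ lies in
\[
V+\spn\{W_j:j\in J\}+A_1\otimes B+A\otimes B_1 .
\]
Modulo $A_1$ and $B_1$, all frontal slices therefore lie in the span of $r'+\Delta u$ matrices of rank at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
The upper bound always holds. Let $T_1$, $T_2$ and $T_3=T'$ be obtained from $T$ by projecting the three factors one after another. At each step, the slices in the direction about to be projected are images of slices of $T$, so they have rank at most $\Delta$. The next random matrix is independent of the current tensor. So by Lemma~\ref{lem:onemode}, with probability at least $97/100$,
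\[
\rk^{(4096\sigma)}(T)\le\rk^{(256\sigma)}(T_1)+\Delta u\le\rk^{(16\sigma)}(T_2)+2\Delta u\le\rk^{(\sigma)}(T')+3\Delta u .
\]
By Lemma~\ref{lem:remove}, $\rk(T)\le\rk(T')+3\Delta u+4096\Delta\sigma$. The last two terms add up to $\frac34\eps n+O(\sqrt n)$, which is at most $\eps n$ for large $n$.
\end{proof}

The main result now follows by combining the two constructions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ and $r$ be given by Theorem~\ref{thm:sparse}, and assume $\delta\le1$. By repeating equations of $S$ we can make $r$ exceed any fixed constant. Apply Theorem~\ref{thm:reduce} with $n=3r$ and $\eps=\delta/6$, and output the $k\times k\times k$ tensor $T'$. This takes polynomial time. Put $a=1/(3C^2)$ and $b=(1+\delta/3)a$.

If $S$ is solvable over $\F$, then $\rk_\F(T')\le r\le ak^2$. Otherwise, with probability at least $9/10$,
\[
\rk_\F(T')\ge(1+\delta)r-3\eps r=(1+\delta/2)r\ge bk^2 ,
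\]
where the last step uses $ak^2=r+O(\sqrt r)$.
\end{proof}

\subsection{Undecidability and Algebraic Degree}

For the next corollary we use the theorem, proved in the recent preprints~\cite{O26,BB26}, that no algorithm decides whether a polynomial with integer coefficients has a rational zero. None of the proofs above depends on it.

\begin{corollary}
There is an $\eps>0$ such that no algorithm computes the rank over $\Q$ of every integer $n\times n\times n$ tensor to within $\eps n^2$. In particular, no algorithm computes it to within a factor $1+\eps$.
\end{corollary}
\begin{proof}
Take $\eps<(b-a)/2$, and suppose that such an algorithm exists. Given $S$, run it on the tensors of Theorem~\ref{thm:main} for all of the finitely many random choices. The system is solvable over $\Q$ if and only if all estimates are less than $(a+b)n^2/2$. The second statement follows since the rank is at most $n^2$.
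\end{proof}

Schaefer and \v{S}tefankovi\v{c}~\cite{SS18} observed that shortest expansions may need complicated algebraic numbers. This remains true if we allow a constant fraction of additional terms.

\begin{corollary}
For every $j$ there is an integer tensor of size polynomial in $j$ and of real rank $r$ such that every expansion with fewer than $(1+\delta)r$ terms over a number field requires that field to have degree at least $2^j$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:sparse} to the system $x_1^2=2$ and $x_{i+1}^2=x_i$ for $1\le i<j$. It has a real solution. Any field over which it is solvable contains a root of the irreducible polynomial $x^{2^j}-2$.
\end{proof}

\begin{remark}\label{rem:three}
For a real tensor, $\rk_\C(T)\le\rk_\R(T)\le3\rk_\C(T)$. Indeed, the real part of a complex tensor of rank $1$ has real rank at most $3$, since two complex numbers can be multiplied using three real products. Applying Theorem~\ref{thm:sparse} to $x^2=-1$ shows that it cannot hold with $\delta>2$. It also follows that the real rank can be approximated within a factor $3$ with an oracle for $\exists\C$. Under the generalized Riemann hypothesis this class lies in the polynomial hierarchy~\cite{K96}. Under that hypothesis, and unless $\exists\R$ lies in the hierarchy too, the complexity of approximating real tensor rank drops somewhere between the factors $1+\delta$ and $3$.
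\end{remark}

\section{Open Questions}

We have not shown that the rank of a $3$-dimensional tensor is $\NP$-hard to approximate within every constant factor. Is it, at least under randomized reductions? Over $\Q$, can the rank be approximated within some constant factor by any algorithm at all? Over $\R$, at which factor does $\exists\R$-hardness end? Finally, does Theorem~\ref{thm:reduce} extend to symmetric rank, and to tensors of order $d$ with target dimension $O(n^{1/(d-1)})$?

\begin{thebibliography}{99}

\bibitem{AFT11}
B. Alexeev, M.~A. Forbes, and J. Tsimerman.
Tensor rank: some lower and upper bounds.
In \emph{Proc. 26th IEEE Conference on Computational Complexity}, 2011.

\bibitem{ALMSS98}
S. Arora, C. Lund, R. Motwani, M. Sudan, and M. Szegedy.
Proof verification and the hardness of approximation problems.
\emph{J. ACM}, 45(3):501--555, 1998.

\bibitem{BM15}
M. Baartse and K. Meer.
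The PCP theorem for NP over the reals.
\emph{Found. Comput. Math.}, 15(3):651--680, 2015.

\bibitem{BB26}
M. Bhargava and A. Burungale.
A Diophantine definition of $\mathbb Z$ in $\mathbb Q$.
arXiv:2611.16130, 2026.

\bibitem{BIJL18}
M. Bl\"aser, C. Ikenmeyer, G. Jindal, and V. Lysikov.
Generalized matrix completion and algebraic natural proofs.
In \emph{Proc. 50th ACM Symposium on Theory of Computing}, 2018.

\bibitem{BLR93}
M. Blum, M. Luby, and R. Rubinfeld.
Self-testing/correcting with applications to numerical problems.
\emph{J. Comput. System Sci.}, 47(3):549--595, 1993.

\bibitem{BC22}
J. Bri\"et and D. Castro-Silva.
Random restrictions of high-rank tensors and polynomial maps.
arXiv:2212.13728.

\bibitem{BFS99}
J.~F. Buss, G.~S. Frandsen, and J.~O. Shallit.
The computational complexity of some problems of linear algebra.
\emph{J. Comput. System Sci.}, 58(3):572--596, 1999.

\bibitem{D07}
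I. Dinur.
The PCP theorem by gap amplification.
\emph{J. ACM}, 54(3), Art.~12, 2007.

\bibitem{F62}
H. Flanders.
On spaces of linear transformations with bounded rank.
\emph{J. London Math. Soc.}, 37:10--16, 1962.

\bibitem{FG15}
M.~A. Forbes and V. Guruswami.
Dimension expanders via rank condensers.
In \emph{Proc. APPROX/RANDOM}, 2015.

\bibitem{HS10}
E. Haramaty and A. Shpilka.
On the structure of cubic and quartic polynomials.
In \emph{Proc. 42nd ACM Symposium on Theory of Computing}, 2010.

\bibitem{H90}
J. H{\aa}stad.
Tensor rank is NP-complete.
\emph{J. Algorithms}, 11(4):644--654, 1990.

\bibitem{H83}
J. Heintz.
Definability and fast quantifier elimination in algebraically closed fields.
\emph{Theoret. Comput. Sci.}, 24(3):239--277, 1983.

\bibitem{K96}
P. Koiran.
Hilbert's Nullstellensatz is in the polynomial hierarchy.
\emph{J. Complexity}, 12(4):273--286, 1996.

\bibitem{O26}
OpenAI.
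Hilbert's tenth problem over the rational numbers.
Preprint, github.com/openai/math, 2026.

\bibitem{RS07}
J. Radhakrishnan and M. Sudan.
On Dinur's proof of the PCP theorem.
\emph{Bull. Amer. Math. Soc.}, 44(1):19--61, 2007.

\bibitem{SS18}
M. Schaefer and D. \v{S}tefankovi\v{c}.
The complexity of tensor rank.
\emph{Theory Comput. Syst.}, 62(5):1161--1174, 2018.

\bibitem{STBV19}
V. Sharan, K.~S. Tai, P. Bailis, and G. Valiant.
Compressed factorization: fast and accurate low-rank factorization of compressively-sensed data.
arXiv:1706.08146.

\bibitem{S16}
Y. Shitov.
How hard is the tensor rank?
arXiv:1611.01559, 2016.

\bibitem{SWZ19}
Z. Song, D.~P. Woodruff, and P. Zhong.
Relative error tensor low rank approximation.
In \emph{Proc. 30th ACM--SIAM Symposium on Discrete Algorithms}, 2019.

\bibitem{St26}
J. Stade.
Probabilistically checkable proofs for the Existential Theory of the Reals.
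arXiv:2605.23517, 2026.

\bibitem{Sw18}
J. Swernofsky.
Tensor rank is hard to approximate.
In \emph{Proc. APPROX/RANDOM}, LIPIcs 116, pages 26:1--26:9, 2018.

\end{thebibliography}

\end{document}
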